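\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,amscd}

\newtheorem{defi}{Definition}[section]
\newtheorem{proposition}[defi]{Proposition}
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{exa}[defi]{Example}
\newtheorem{corollary}[defi]{Corollary}
\newtheorem{remark}[defi]{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spf}{Spf}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\B}{{\rm B}}
\newcommand{\Qpur}{{\mathbb Q}_p^{\rm ur}}
\newcommand{\mmod}{/\!\!/}
\newcommand{\la}{\longrightarrow}

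\title{Wild monodromy and semilinear liftings of automorphisms of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L/K$ be a finite Galois extension of complete discretely valued fields of
mixed characteristic $(0,p)$, with perfect residue fields and group $G$.
We ask which actions of $G$ on a stable curve in characteristic $p$ come from
the stable reduction of a smooth curve over $K$.
We show that all of them do if $p$ is the trace of an element of the maximal
ideal of $\OO_L$.
It follows that every $p$-group of automorphisms of a stable curve is a
monodromy group over a tame extension of $\Qpur$, and that for a big action any
ramified extension will do.
Behind this is a lifting theorem that holds for all finite groups: every action
of $G$ on $k[[z]]$ lifts semilinearly to the regular local ring
$W(k)[[t_\sigma : \sigma\in G]]/(p-\sum t_\sigma)$.
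Its proof uses the description of $\F_p$ as an $\E_2$-ring spectrum due to
Hopkins and Mahowald.
\end{abstract}

\section{Introduction}

Let $K$ be a complete discretely valued field of mixed characteristic $(0,p)$
and absolute ramification index $e$. Assume for now that its residue field $k$
is algebraically closed, and write $\Qpur$ for the fraction field of $W(k)$.
A smooth proper curve $C/K$ of genus at least $2$ acquires a stable reduction
$X$ over a smallest extension $K'/K$, and there is an injection
\begin{equation}\label{inj}
\Gal(K'/K)\hookrightarrow \Aut_k(X).
\end{equation}
Our subject is the inverse problem: given $K$, a stable curve $X$ and a Galois
action on $X$, find $C$.

For abelian varieties the possible groups were studied by Silverberg and Zarhin
\cite{Si-Za}, mainly in equal characteristic, and by Philip \cite{Ph1},
\cite{Ph2} over number fields that are allowed to vary.
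For $p$-cyclic covers of the line, Lehr and Matignon \cite{Le-Ma1} bounded $K'$
by means of their monodromy polynomial. They asked whether the image of
\eqref{inj} can have the largest possible $p$-part, and gave examples over tame
extensions of $\Qpur$ where it does.
Chr\'etien and Matignon \cite{Ch-Ma} and Chr\'etien \cite{Ch} then treated the
reductions $w^p-w=tR(t)$, with $R$ additive of degree $q$, over a field with
$e=(p-1)(q+1)$. These results on curves rest on explicit equations.

If a group of automorphisms of $X$ lifts with $X$ to $\OO_K$, one can try to
obtain $C$ by twisting. Actions of cyclic groups on smooth curves lift to
characteristic $0$ by Obus--Wewers \cite{Ob-We} and Pop \cite{Po}, and the
recent preprint \cite{Ha} treats the dihedral groups of order $2p^n$, $p$ odd.
For odd $p$, however, every other inertia group has actions that lift to no
discrete valuation ring of characteristic $0$ (cf.\ \cite{CGH}). The very
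large $p$-groups considered in \cite{Le-Ma1} even violate the Hurwitz bound.
What the inverse problem requires is a lifting in which the group also acts on
the ring of constants. We show that such liftings exist for all groups and all
actions, over one explicit ring that depends only on the group.

Section \ref{s2} fixes the terminology and introduces this {\it trace ring}
$$U_G=W(k)[[t_\sigma:\sigma\in G]]\big/\big(p-\textstyle\sum_{\sigma}t_\sigma\big).$$
If $G=\Gal(L/K)$, there is an equivariant local homomorphism $U_G\to\OO_L$
exactly when the ramification groups satisfy
\begin{equation}\label{cond}
\sum_{i\ge1}(|G_i|-1)<v_L(p).
\end{equation}

The essential step is in section \ref{s3}. Theorem \ref{local} says that every
action of $G$ on $k[[z]]$ lifts to $U_G[[Z]]$.
A direct induction on the degree in the $t_\sigma$ stops in degree $p$, where
monomials can have stabilizers of order $p$ and obstruction groups appear.
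We replace monomials by configurations of distinct points of ${\mathbb R}^3$
labelled by $G$. On these $G$ acts freely, and the obstructions vanish.
The price is that the base is now an $\E_2$-ring spectrum. Two facts make this
affordable. A polynomial ring in one variable is a free associative algebra, so
its automorphisms make sense over such a base. And by the theorem of Hopkins and
Mahowald, imposing $p=0$ on $\E_2$-rings gives exactly $\F_p$.
The use of $\E_2$-rings as bases for associative deformation problems comes from
Lurie \cite{Lu3}. For $G=1$, the rings we use are close to a filtration of the
sphere spectrum given by Hill and Lawson (\cite{Hi-La} \S8).

Section \ref{s4} passes from discs to stable curves, by a semilinear version of
the local--global principle of Green--Matignon \cite{Gr-Ma} and Bertin--M\'ezard
\cite{Be-Me}.

The main result, Theorem \ref{main}, is proved in section \ref{s5}: under
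\eqref{cond}, every action of $\Gal(L/K)$ on a stable curve is the Galois action
on the reduction of a smooth curve over $K$. The condition involves neither the
curve nor its genus, and the residue field need only be perfect.
Corollary \ref{maximal} gives maximal wild monodromy for every stable curve over
a tame extension of $\Qpur$. Corollary \ref{big} shows that $e\ge2$ suffices for
all big actions, among them those of \cite{Ch-Ma} and \cite{Ch}.
We do not know whether \eqref{cond} can be dropped (cf.\ Remark \ref{limits}).

\section{Stable models and semilinear actions}\label{s2}

From now on $k$ is a perfect field of characteristic $p$, $G$ is a finite group,
and stable curves have genus at least $2$. If $G$ acts on a ring $A$, an action
on an $A$-algebra or an $A$-scheme is {\it semilinear} if the structure map is
equivariant. Actions are not assumed faithful.

\subsection{Finite monodromy}

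Let $K$ be complete and discretely valued of characteristic $0$, and $L/K$ a
finite Galois extension with group $G$ and residue field $k$. Put $e=v_K(p)$.
Let $C/K$ be a smooth proper geometrically connected curve of genus at least
$2$. If $C_L$ has a stable model over $\OO_L$, this model is unique, so $G$ acts
semilinearly on it and on its special fiber $X$. We recall the following
(cf.\ \cite{De-Mu} Cor.2.7 and \cite{Le-Ma1} \S2).

\begin{theorem}[Deligne--Mumford]\label{DM}
For $L$ large enough, $C_L$ has a stable model. If $k$ is algebraically closed,
the fixed field $K'$ of the kernel of $G\to\Aut_k(X)$ is the smallest extension
of $K$ over which $C$ has a stable model.
\end{theorem}

\begin{defi}\rm
The image of the inertia group $G_0$ in $\Aut_k(X)$ is the {\it monodromy group}
of $C$. For $k$ algebraically closed, we say that $C$ has {\it maximal wild
monodromy} if this group contains a Sylow $p$-subgroup of $\Aut_k(X)$.
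\end{defi}

\subsection{The trace condition}

\begin{defi}\rm
A {\it $G$-ring} is a complete noetherian local ring $A$ with residue field $k$,
with an action of $G$ by ring automorphisms. It satisfies the {\it trace
condition} if $p=\Tr_G(a):=\sum_{\sigma\in G}\sigma(a)$ for some $a\in\m_A$.
Given an action of $G$ on $k$, the {\it trace ring} is the $G$-ring
$$U_G=W(k)[[t_\sigma:\sigma\in G]]\big/\big(p-\textstyle\sum_\sigma t_\sigma\big),
\qquad \tau(t_\sigma)=t_{\tau\sigma},$$
where $G$ acts on $W(k)$ through $k$.
\end{defi}

\noindent The ring $U_G$ is a power series ring in $|G|-1$ variables over $W(k)$,
and the $t_\sigma$ generate its maximal ideal. For any $G$-ring $A$, the
canonical map $W(k)\to A$ is equivariant.

\begin{lemma}\label{sub}
Let $A$ satisfy the trace condition. Let $H'$ be a subgroup of $G$ and $H_0$ a
normal subgroup of $H'$ acting trivially on $k$. Then there is an
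$H'$-equivariant local $W(k)$-algebra homomorphism $U_{H'/H_0}\to A$.
\end{lemma}

\begin{proof}
Let $p=\Tr_G(a)$ with $a\in\m_A$. Put $a'=\sum\gamma(a)$, where $\gamma$ runs
over representatives of $H'\backslash G$. Then $\Tr_{H'}(a')=p$, and we send
$t_{\sigma H_0}$ to $\sigma(\Tr_{H_0}(a'))$.
\end{proof}

\begin{lemma}\label{diff}
The $G$-ring $\OO_L$ satisfies the trace condition if and only if \eqref{cond}
holds. This is the case if the largest upper ramification break $u$ of $L/K$
satisfies $u\le e$.
\end{lemma}

\begin{proof}
The different has exponent $d=\sum_{i\ge0}(|G_i|-1)$, and
$\Tr_G(\m_L)\subset\m_K^{e+1}$ if and only if $d+1\ge(e+1)|G_0|$
(cf.\ \cite{Se} III Prop.7, IV Prop.4). The negation of this inequality is
\eqref{cond}. If $G_1=1$ then \eqref{cond} is clear. Otherwise let $s$ be the
largest lower break. Then
\begin{equation}\label{break}
u\,|G_0|=\sum_{i=1}^{s}|G_i|,
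\end{equation}
which exceeds the left side of \eqref{cond}.
\end{proof}

\section{Lifting actions on the formal disc}\label{s3}

Every automorphism of the ring $k[[z]]$ is continuous, and preserves $k$, the
largest perfect subring. This section is devoted to the following result.

\begin{theorem}\label{local}
Every action of $G$ on the ring $k[[z]]$ is the reduction of a semilinear action
on $U_G[[Z]]$ that preserves the ideal $(Z)$.
\end{theorem}

For a commutative ring $A$, let $N(A)$ be the group of $A$-automorphisms
$Z\mapsto a_1Z+a_2Z^2+\cdots$ of $A[[Z]]$, where $a_1\in A^\times$.
Write the action of $\sigma$ on $k[[z]]$ as its action on coefficients followed
by an element $c_\sigma\in N(k)$. Then $c$ is a $1$-cocycle, and we must lift it
to a $1$-cocycle with values in $N(U_G)$.

\subsection{Ring spectra}

We work with the $\infty$-categories of spaces and spectra, as in \cite{Lu1}.
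The sphere spectrum is $\Sph$, an unadorned $\otimes$ is over $\Sph$, and
ordinary commutative rings are regarded as ring spectra. An object with
$G$-action is a functor on $\B G$. Its limit, the homotopy fixed points, is
denoted $(-)^{hG}$.

The left modules over an $\E_n$-ring form an $\E_{n-1}$-monoidal
$\infty$-category, and base change is an $\E_{n-1}$-monoidal functor that
preserves colimits (cf.\ \cite{Lu1} \S4.8.5, \S7.1.2).
Let $\Lambda$ be a connective $\E_3$-ring and $y\in\Omega^\infty\Lambda$. We write
$\Lambda\mmod y$ for the $\E_2$-algebra in $\Lambda$-modules that is freely
generated by a nullhomotopy of $y$. It is a connective $\E_2$-ring, functorial in
$(\Lambda,y)$. By the universal property, $\pi_0(\Lambda\mmod y)=\pi_0\Lambda/(y)$,
and for a map $(\Lambda,y)\to(\Lambda',y')$ we have
\begin{equation}\label{bc}
\Lambda'\mmod y'\simeq\Lambda'\otimes_\Lambda(\Lambda\mmod y).
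\end{equation}

\begin{theorem}[Hopkins--Mahowald]\label{HM}
The map of $\E_2$-rings $\Sph\mmod p\to\F_p$ is an equivalence.
\end{theorem}

\noindent For this formulation see \cite{An-Ba} \S5 or \cite{MNN} \S4.
(Localizing or completing $\Sph$ at $p$ does not change $\Sph\mmod p$, whose
homotopy groups are killed by $p$.)

We also use the spherical Witt vectors (cf.\ \cite{Lu2} Example 5.2.7). These form
a connective $\E_\infty$-ring $\Sph_{W(k)}$, functorial in $k$, with
$\pi_0\Sph_{W(k)}=W(k)$ and $\Sph_{W(k)}\otimes\F_p\simeq k$.

\subsection{Automorphisms of the disc over an $\E_2$-ring}

Let $\mathcal A$ be the $\infty$-category of connective $\E_2$-rings $R$ with a
map to $k$ such that $\pi_0R\to k$ is surjective with nilpotent kernel.
We call a map {\it surjective} if it is so on $\pi_0$. We call a square of rings
{\it cartesian} if its underlying square of spectra is cartesian.

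\begin{proposition}\label{N}
There is a functor $N$ from $\mathcal A$ to group objects in spaces such that

\noindent i) on ordinary rings it is the functor $N$ defined above;

\noindent ii) it preserves surjective maps;

\noindent iii) it preserves cartesian squares.
\end{proposition}

\begin{proof}
Let $\mathcal F$ be the $\infty$-category of spectra with a complete decreasing
filtration, with the completed tensor product (cf.\ \cite{Gw-Pa}). Let
$\Sph\langle n\rangle$ be the sphere placed in filtration $n$. An $\E_2$-ring $R$,
placed in filtration $0$, has a monoidal $\infty$-category of left modules in
$\mathcal F$. Let $R[[Z]]$ be the free associative algebra on
$R\otimes\Sph\langle1\rangle$ in this $\infty$-category. Its underlying object is the
completion of $\bigoplus_{n\ge0}R\otimes\Sph\langle n\rangle$. Base change preserves
free algebras, so the monoid $E(R)$ of algebra endomorphisms of $R[[Z]]$ is a
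functor of $R$. Freeness gives a natural equivalence of spaces
\begin{equation}\label{end}
E(R)\simeq\Map_{\mathcal F}(\Sph\langle1\rangle,R[[Z]])
\simeq\prod_{n\ge1}\Omega^\infty R.
\end{equation}
If $R$ is an ordinary commutative ring, $E(R)$ is discrete, and is the monoid of
substitutions $Z\mapsto\sum_{n\ge1}a_nZ^n$.

Define $N(R)$ as the union of the invertible components of $E(R)$. This gives i).
By \eqref{end} the map of monoids $\pi_0E(R)\to E(\pi_0R)$ is bijective. As
$\pi_0R$ is local with residue field $k$, it follows that $N(R)$ is the preimage
of $N(k)$ in $E(R)$. Now ii) and iii) follow from \eqref{end}.
\end{proof}

The cocycle $c$ defines an equivariant map from a point to the classifying space
$\B N(k)$. For $R\in\mathcal A$ put
$$\M(R)=\B N(R)\times_{\B N(k)}\{*\}.$$
This space is connected by ii), and $\M(k)$ is a point. If $G$ acts on $R$ and
the map $R\to k$ is equivariant, then $G$ acts on $\M(R)$. For an ordinary ring
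$R$, the set $\pi_0(\M(R)^{hG})$ is the set of cocycles $G\to N(R)$ lifting $c$,
modulo the usual action of the kernel of $N(R)\to N(k)$.

\begin{lemma}\label{cart}
The functor $\M$ preserves each cartesian square in which one of the two maps to
the final vertex is surjective.
\end{lemma}

\begin{proof}
Let $R=R'\times_{R'''}R''$ be such a square. The space
$\B N(R')\times_{\B N(R''')}\B N(R'')$ is connected by ii), and its loop space is
$N(R)$ by iii). So it is $\B N(R)$. Now take fibers over $\B N(k)$.
\end{proof}

\subsection{An $\E_2$-ring above the trace ring}

Let $I$ be a connective nonunital $\E_3$-ring with $\pi_0I$ nilpotent, and let
$x\in\Omega^\infty I$. Write $\Sph\oplus I$ for the $\E_3$-ring obtained by
adjoining a unit, and define
$$R(I,x)=\Sph_{W(k)}\otimes\big((\Sph\oplus I)\mmod(p-x)\big).$$
Theorem \ref{HM} gives
\begin{equation}\label{zero}
R(0,0)\simeq k.
\end{equation}
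The map $I\to0$ thus induces $R(I,x)\to k$. Moreover
\begin{equation}\label{pi0}
\pi_0R(I,x)=\big(W(k)\otimes_\Z(\Z\oplus\pi_0I)\big)/(p-x),
\end{equation}
so $R(I,x)$ lies in $\mathcal A$. A surjective map of pairs $(I,x)$ induces a
surjective map of rings. A cartesian square of pairs induces a cartesian square
of rings: apply \eqref{bc}, taking for $\Lambda$ the ring $\Sph\oplus I$ at the
initial vertex, and use the exactness of the tensor product. If $G$ acts on
$(I,x)$, we let it act on both factors of $R(I,x)$.

For $j\ge0$, let ${\mathcal C}_j$ be the $\infty$-category of nonunital
$\E_3$-algebras in graded spectra that vanish outside the weights $1,\dots,j$.
Its free objects are given by the usual formula (cf.\ \cite{Lu1} \S3.1.3), with
the terms of weight greater than $j$ discarded. Its geometric realizations are
computed on underlying graded spectra. Summing over the weights, we regard its
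objects as nonunital $\E_3$-rings. For $j\ge 1$ and a spectrum $M$, let
$M(j)\in{\mathcal C}_j$ be the free object on $M$ placed in weight $j$. Its
underlying spectrum is $M$.

Let $I_j\in{\mathcal C}_j$ be the free object on $\Sigma^\infty_+G$ placed in
weight $1$, with $G$ acting by left multiplication. Thus $I_0=0$, and
$$I_j=D_1\oplus\dots\oplus D_j,\qquad D_i=\Sigma^\infty_+Y_i,\qquad
Y_i=\Conf_i({\mathbb R}^3)\times_{\mathfrak S_i}G^i.$$
Here $Y_i$ is the space of sets of $i$ distinct points of ${\mathbb R}^3$, each
point labelled by an element of $G$. The diagonal
$\Sph\to\prod_G\Sph\simeq\Sigma^\infty_+G$ is equivariant. It defines homotopy
fixed points $x\in\Omega^\infty I_j$, compatible with the maps $I_j\to I_{j-1}$.
Put $R_j=R(I_j,x)$.

Since $\Conf_i({\mathbb R}^3)$ is connected, the components of $Y_i$ correspond to
the monomials of degree $i$ in variables $t_\sigma$. So $\Z\oplus\pi_0I_j$ is the
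polynomial ring $\Z[t_\sigma]$ truncated above degree $j$, and the class of $x$ is
$\sum t_\sigma$. From \eqref{zero} and \eqref{pi0} we get, equivariantly,
\begin{equation}\label{trunc}
R_0\simeq k,\qquad \pi_0R_j=U_G/\m^{j+1}.
\end{equation}

\begin{lemma}\label{tower}
For $j\ge1$ there is a $G$-equivariant cartesian square in ${\mathcal C}_j$
$$\begin{CD}
I_j @>>> I_{j-1}\\
@VVV @VVV\\
0 @>>> (\Sigma D_j)(j).
\end{CD}$$
\end{lemma}

\begin{proof}
For $I\in{\mathcal C}_j$ and a spectrum $M$, the natural map from $I\oplus M$ to
the underlying spectrum of the coproduct $I\sqcup M(j)$ is an equivalence. For
free $I$ this holds because every product involving $M$ has weight greater than
$j$. The general case follows by writing $I$ as a geometric realization of free
objects. A pushout is the geometric realization of a bar construction, whose
terms are coproducts. Hence every pushout of the form $0\leftarrow M(j)\to I$ in
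${\mathcal C}_j$ is also a pushout of spectra.

Consider the diagram
$$\begin{CD}
D_j(j) @>>> I_j @>>> 0\\
@VVV @VVV @VVV\\
0 @>>> I_{j-1} @>>> Q.
\end{CD}$$
The first map comes from the inclusion of the part of weight $j$. The left square
commutes in a unique way, as $I_{j-1}$ vanishes in weight $j$. It is a pushout of
spectra, hence a pushout in ${\mathcal C}_j$ by the first paragraph. Define $Q$
so that the right square is a pushout in ${\mathcal C}_j$. Then so is the outer
rectangle. The functor $M\mapsto M(j)$ preserves colimits, so
$Q\simeq(\Sigma D_j)(j)$. The left square and the outer rectangle are pushouts of
spectra. Hence so is the right square, which is therefore cartesian. All the steps
are functorial, and so equivariant.
\end{proof}

For $j\ge1$ and a connective spectrum $M$ with $G$-action, put
$\Phi_j(M)=\M(R(M(j),0))$. This is a connected space with $G$-action. Since
$\Phi_j(0)$ is a point by \eqref{zero}, it has a fixed base point.

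\begin{lemma}\label{vanish}
The space $\Phi_j(\Sigma D_j)^{hG}$ is connected.
\end{lemma}

\begin{proof}
Call $M$ {\it good} if $\Phi_j(M)^{hG}$ is connected. Let $M'\to M\to M''$ be a
cofiber sequence of connective spectra with $G$-action. Then $M\to M''$ is
surjective, and Lemma \ref{cart} gives a fiber sequence
$$\Phi_j(M')^{hG}\la\Phi_j(M)^{hG}\la\Phi_j(M'')^{hG}.$$
So $M$ is good if $M'$ and $M''$ are.

Lemma \ref{cart} also shows that $\Phi_j$ takes finite direct sums to products.
Let $M=\Sigma^n\Sigma^\infty_+G\simeq\prod_G\Sigma^n\Sph$, with $n\ge0$.
Projection to one factor gives a map $\Phi_j(M)\to\Phi_j(\Sigma^n\Sph)$. The
adjoint equivariant map to the coinduced space $\Map(G,\Phi_j(\Sigma^n\Sph))$ is
then an equivalence. Hence $\Phi_j(M)^{hG}\simeq\Phi_j(\Sigma^n\Sph)$, and $M$ is
good.

The group $G$ acts freely on $Y_j$: an element that fixes a labelled
configuration fixes the label of each of its points. The quotient $Y_j/G$ is a
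finite covering of $\Conf_j({\mathbb R}^3)/\mathfrak S_j$, so it has the homotopy
type of a finite CW complex. Thus $Y_j$ is equivalent to a finite CW complex
whose cells are freely permuted by $G$. It follows that $\Sigma D_j$ is built by
finitely many cofiber sequences from spectra $\Sigma^n\Sigma^\infty_+G$ with
$n\ge1$. So it is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
The point $x\in\Omega^\infty I_j$ turns the square of Lemma \ref{tower} into an
equivariant square of pairs, whose bottom row is
$(0,0)\to((\Sigma D_j)(j),0)$. This map is surjective, because
$\pi_0\Sigma D_j=0$. Apply $R(-,-)$, then $\M$, then $(-)^{hG}$. By \eqref{zero}
and Lemma \ref{cart} we obtain a fiber sequence
$$\M(R_j)^{hG}\la\M(R_{j-1})^{hG}\la\Phi_j(\Sigma D_j)^{hG}.$$
By Lemma \ref{vanish} the first map is surjective on components. The space
$\M(R_0)^{hG}$ is a point, so we can choose compatible components of all the
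$\M(R_j)^{hG}$.

Take their images under $R_j\to\pi_0R_j$. By \eqref{trunc} we get cocycles
$c^{(j)}:G\to N(U_G/\m^{j+1})$ lifting $c$, such that $c^{(j-1)}$ and the
reduction of $c^{(j)}$ are cohomologous by an element with trivial image in
$N(k)$. Lifting these elements, we may successively modify the $c^{(j)}$ so that
$c^{(j)}$ reduces to $c^{(j-1)}$. Their limit is the required cocycle.
\end{proof}

\begin{remark}\rm
a) Only the properties listed in Proposition \ref{N} were used, and they also
hold for ${\rm GL}_n$. So every finite-dimensional representation of $G$ over $k$
lifts to a semilinear action on a free $U_G$-module.

b) Smoothness of a deformation space is not enough for a result of this kind.
Let $G=\Z/p\Z$ act trivially on $k$, and permute the variables of the formally
smooth $W(k)$-algebra $W(k)[[h_\sigma]]/(\prod_\sigma(1+h_\sigma)-1-p)$. An
equivariant local homomorphism to $U_G$ would give $h\in\m$ with
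$\prod_\sigma\sigma(1+h)=1+p$. Modulo $\m^2$ this forces
$h\equiv\sum a_\sigma t_\sigma$ with $\sum a_\sigma=1$ in $k$. Apply the
homomorphism $U_G\to k[[t]]$ that sends every $t_\sigma$ to $t$. We get
$(1+t+\cdots)^p=1$, which is absurd.
\end{remark}

\section{Lifting actions on stable curves}\label{s4}

The following lemma adapts the local--global principle of \cite{Gr-Ma} and
\cite{Be-Me} to semilinear actions.

\begin{lemma}\label{patch}
Let $H$ be a finite group and $A$ an $H$-ring. Let $H$ act faithfully and
semilinearly on a smooth proper connected curve $Y/k$. Let $S\subset Y(k)$ be a
finite nonempty $H$-stable set such that $V=Y-S$ is \'etale over $V/H$. Suppose
that for each $y\in S$ the action of the stabilizer $H_y$ on
$\widehat\OO_{Y,y}$ lifts to a semilinear action on $A[[Z]]$ preserving $(Z)$.
Then $Y$ lifts, with its semilinear action, to a smooth proper curve over $A$, and
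$S$ lifts to a set of sections permuted by $H$.
\end{lemma}

\begin{proof}
Choose one local lifting for each orbit in $S$, and induce from $H_y$ to $H$. This
gives a semilinear action of $H$ on ${\mathbb D}=\coprod_{y\in S}\Spf A[[Z_y]]$
that permutes the zero sections and lifts the action on the completion of $Y$
along $S$.

Put $A_n=A/\m_A^{n}$. A {\it framed lifting} over $A_n$ is a lifting of the marked
curve $(Y,S)$, with an isomorphism between its completion along the sections and
${\mathbb D}\otimes A_n$. The isomorphism must respect the sections and lift the
given one over $k$. Framed liftings have no nontrivial automorphisms. The group
$H$ acts on their isomorphism classes by transport of structure. A fixed class is
therefore the same as a framed lifting with a semilinear action that is
compatible with the action on ${\mathbb D}$.

Suppose a fixed class over $A_n$ is given, and put $J=\m_A^n/\m_A^{n+1}$. Smooth
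curves, sections and formal coordinates are unobstructed. So the classes over
$A_{n+1}$ that extend the given one form a nonempty $H$-equivariant torsor under
$T=\varprojlim_rH^1(Y,\Theta(-rS))\otimes_kJ$, where $\Theta$ is the tangent sheaf.
There is an exact sequence
$$0\la H^0(V,\Theta)\otimes_kJ\la
\bigoplus_{y\in S}k((z_y))\tfrac{\partial}{\partial z_y}\otimes_kJ\la T\la0 .$$
The first two terms are $\OO(V)$-modules with semilinear action. Since $V\to V/H$
is an \'etale $H$-torsor of affine schemes, $\OO(V)$ contains an element of trace
$1$. These two terms therefore have no cohomology in positive degrees, and
$H^1(H,T)=0$. So the torsor has a fixed point. We conclude by induction on $n$
and Grothendieck's existence theorem.
\end{proof}

\begin{defi}\rm
Let $G$ act semilinearly on a stable curve $X/k$ with normalization $\tilde X$.
For a component $Y$ of $\tilde X$, let $H_Y$ be the group of automorphisms of the
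scheme $Y$ induced by its stabilizer. The action is {\it split} if there is a
finite $G$-stable set $S\subset\tilde X(k)$ that meets every component and
contains the points above the nodes and the ramification points of all the maps
$Y\to Y/H_Y$.
\end{defi}

\noindent Over an algebraically closed field every action is split.

\begin{theorem}\label{global}
Let $A$ be a $G$-ring that satisfies the trace condition, for instance $U_G$.
Every stable curve over $k$ with a split semilinear action of $G$ lifts to a
stable curve over $A$ with a semilinear action of $G$.
\end{theorem}

\begin{proof}
Let $Y$ be a component of $\tilde X$, with stabilizer $H'$, and put $H=H_Y$. The
kernel of $H'\to H$ acts trivially on $k$. For $y\in S\cap Y$, Theorem
\ref{local} lifts the action of $H_y$ on $\widehat\OO_{Y,y}$ over $U_{H_y}$, hence
over $U_H$ by Lemma \ref{sub}. Lemma \ref{patch} then lifts $(Y,S\cap Y)$ over
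$U_H$. Base change along the map $U_H\to A$ of Lemma \ref{sub} gives a marked
curve over $A$ with a semilinear action of $H'$.

Do this for one component in each orbit, and induce to $G$. We get a lifting of
$(\tilde X,S)$ with a semilinear action of $G$. Finally, identify the two sections
that correspond to each node of $X$. This gluing is functorial and commutes with
base change (cf.\ \cite{Kn} Thm.3.4). It yields a stable curve over $A$ with the
required action.
\end{proof}

\section{Construction of curves with prescribed monodromy}\label{s5}

We come to the main result. The notation $K$, $L$, $k$, $e$ and $G=\Gal(L/K)$ is
that of section \ref{s2}.

\begin{theorem}\label{main}
Assume that $p\in\Tr_{L/K}(\m_L)$, or equivalently that
$$\sum_{i\ge1}(|G_i|-1)<v_L(p).$$
Let $X/k$ be a stable curve with a semilinear action of $G$. Then there is a
smooth proper geometrically connected curve $C/K$ such that $C_L$ has a stable
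model over $\OO_L$ whose special fiber is $G$-equivariantly isomorphic to $X$.
\end{theorem}

\begin{proof}
The two conditions are equivalent by Lemma \ref{diff}. They are unchanged if we
replace $L$ by an unramified extension that is Galois over $K$, and the conclusion
descends along such an extension. So we may assume that the action is split.

Let $g$ be the genus of $X$ and $n=3g-3$. The universal deformation of $X$ over
$\OO_L$ has base ${\mathcal R}=\OO_L[[s_1,\dots,s_n]]$, and its singular fibers lie
over the zero locus of a nonzero element $\Delta\in\mathcal R$ (cf.\ \cite{De-Mu}
\S1). By universality, $G$ acts semilinearly on $\mathcal R$ and on the universal
curve. It acts by $y\mapsto\sigma y\sigma^{-1}$ on the set of $\OO_L$-algebra
homomorphisms $y:{\mathcal R}\to\OO_L$. The fixed points correspond to the liftings
of $X$ with its action. Theorem \ref{global} provides a fixed point $y_0$, and we
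now move it off the zero locus of $\Delta$.

We may assume that the kernel $\mathfrak a$ of $y_0$ is $(s_1,\dots,s_n)$. By
Hilbert's Theorem 90, the $L$-vector space $({\mathfrak a}/{\mathfrak a}^2)[1/p]$
has a $G$-invariant basis. Lift it, average over $G$ and multiply by a power of
$p$. This gives invariant elements $w_1,\dots,w_n\in\mathfrak a$ whose linear
terms are independent over $L$. The balls
$\{y: y({\mathfrak a})\subset\m_L^r\}$ are $G$-stable. For large $r$, the map
$w=(w_1,\dots,w_n)$ is an analytic isomorphism from this ball onto a neighborhood
of $0$ in $L^n$, by the inverse function theorem. It is equivariant, so every
point $y$ of the ball with $w(y)\in K^n$ is fixed by $G$. Near $0$ the function
$\Delta\circ w^{-1}$ is a nonzero convergent power series, and cannot vanish on a
neighborhood of $0$ in $K^n$. Hence there is a fixed point $y$ with
$y(\Delta)\ne0$.

This point gives a stable curve over $\OO_L$ with smooth generic fiber, and a
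semilinear action of $G$ that lifts the action on $X$. By Galois descent the
generic fiber is $C_L$ for a curve $C/K$, and $C$ has the required properties.
\end{proof}

To find suitable extensions $L/K$ we use a theorem of Deligne \cite{De}. Let
$\kappa$ be the residue field of $K$, so that $\OO_K/p\simeq\kappa[\xi]/(\xi^e)$. Then
the absolute Galois groups of $K$ and of $\kappa((\xi))$ become isomorphic modulo
their ramification subgroups of upper index $e$. The isomorphism respects the
ramification filtrations and the actions on the residue fields. So a Galois
extension of $\kappa((\xi))$ with largest upper break $u<e$ has a counterpart $L/K$
with the same group and filtration. By Lemma \ref{diff}, Theorem \ref{main}
applies to it.

\begin{corollary}\label{maximal}
Let $k$ be algebraically closed and $X/k$ a stable curve. Let
$G\subset\Aut_k(X)$ be an extension of a cyclic group of order prime to $p$ by a
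normal $p$-subgroup. Then $G$ is the monodromy group of a curve $C/K$ with stable
reduction $X$, as soon as $e$ exceeds a bound that depends only on $k$ and the
abstract group $G$. In particular, every stable curve is the reduction of a curve
with maximal wild monodromy over a finite tame extension of $\Qpur$.
\end{corollary}

\begin{proof}
Every such $G$ is the Galois group of an extension of $k((\xi))$ (cf.\ \cite{CGH}
\S2). Take as bound the largest upper break of one such extension. For the last
assertion, take for $G$ a Sylow $p$-subgroup, and $K=\Qpur(p^{1/e})$ with $e$
large and prime to $p$.
\end{proof}

Following Lehr and Matignon, a $p$-group $G$ of automorphisms of a smooth curve
of genus $g\ge2$ is a {\it big action} if $|G|>2pg/(p-1)$. Such a group fixes a
point (cf.\ \cite{Le-Ma2} \S8).

\begin{corollary}\label{big}
Let $k$ be algebraically closed and $X/k$ a smooth proper connected curve of genus
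$g\ge2$. Let $G\subset\Aut_k(X)$ fix a point, and let $P$ be its Sylow
$p$-subgroup. If
$$e\,[G:P]>1+\frac{2pg}{(p-1)|P|},$$
then $G$ is the monodromy group of a curve $C/K$ with stable reduction $X$. One
can choose $C$ so that \eqref{inj} identifies the ramification filtration of
$K'/K$ with that of $G$ at the fixed point. In particular, every big action is a
monodromy group over every $K$ with $e\ge2$.
\end{corollary}

\begin{proof}
The completed function field of $X$ at the fixed point is a $G$-extension of a
field $k((\xi))$. It suffices to show that its largest upper break $u$ is less than
$e$. This is clear if $P=1$. Otherwise, the Hurwitz formula for $X\to X/P$ gives
$\sum_{i\ge2}(|G_i|-1)\le2g$. For a nontrivial $p$-group $G_i$ we have
$|G_i|\le\frac{p}{p-1}(|G_i|-1)$. So \eqref{break} gives
$u\,|G|\le|P|+2pg/(p-1)$, and $u<e$.
\end{proof}

\begin{remark}\label{limits}\rm
a) Theorem \ref{global} is false without a hypothesis on $A$. For a trivial
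action on $A$ it would solve the usual lifting problem, which fails for most
groups. We do not know whether Theorem \ref{main} needs its hypothesis, nor
whether Corollary \ref{maximal} always holds with $e=1$.

b) The curves of \cite{Le-Ma1}, \cite{Ch-Ma} and \cite{Ch} are $p$-cyclic covers of
the line, given by equations. Our proof provides no equations, and $C$ need not be
such a cover even if $X$ is one.
\end{remark}

We close with two examples that apply to absolutely unramified fields.

\begin{exa}[Elementary abelian groups]\rm
Let $k$ be algebraically closed, $\pi$ a uniformizer of $K$ and $q=p^r$. Let
$L=K(y)$, where $y$ is a root of $f(Y)=Y^q-Y-1/\pi$. Then $1/y$ is a root of the
Eisenstein polynomial $T^q+\pi T^{q-1}-\pi$. So it is a uniformizer with trace
$-\pi$, and the trace condition holds. Since $v_K(py^{q-1})>0$, we have
$f(y+T)\equiv T^q-T$ modulo $\m_L$. By Hensel's lemma $L/K$ is Galois, and
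$\sigma\mapsto\sigma(y)-y$ induces an isomorphism from its group onto $\F_q$.

Hence every elementary abelian $p$-group of automorphisms of a stable curve is a
monodromy group over every $K$, and in particular over $\Qpur$.
\end{exa}

\begin{exa}[The Hermitian curve over $\Q_p$]\rm
Let $q\ge3$ be a power of $p$, and let $X/\F_{q^2}$ be the curve $y^q+y=x^{q+1}$,
of genus $q(q-1)/2$. The stabilizer $G_0$ of its point at infinity has order
$q^3(q^2-1)$. Its ramification groups satisfy $|G_1|=q^3$,
$|G_2|=\dots=|G_{q+1}|=q$ and $G_{q+2}=1$. The group
$G=G_0\rtimes\Gal(\F_{q^2}/\F_p)$ acts semilinearly on $X$. The completed function
field at infinity is a $G$-extension of a field $\F_p((\xi))$, and \eqref{break}
gives $u=1/(q(q-1))<1$.

So there is a curve over $\Q_p$ itself with potentially good reduction $X$, whose
monodromy group is all of $G_0$.
\end{exa}

\end{document}
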